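# Sharp noise sensitivity of last passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Resample each weight of exponential or geometric last passage percolation independently with probability $1-e^{-t}$. We prove that the passage time across an $n\times n$ square decorrelates if and only if $\lambda=tn^{1/3}\to\infty$. For $t\le1$ the correlation is $\lambda^{-1+o(1)}$, and the expected overlap of the two geodesics is $n\lambda^{-2+o(1)}$. The two passage time fields converge to independent directed landscapes. This settles the threshold and site-resampling problems of Ahlberg, Hillairet and Toropova.

## 1. Introduction

Let $(\omega_v)_{v\in\mathbb Z^2}$ be i.i.d., either exponential with mean one or geometric with $\mathbb P(\omega_v=j)=(1-q)q^j$, $j\ge0$. Let $T_n$ be the maximal weight of an up-right path from $(1,1)$ to $(n,n)$, and let $\gamma_n$ be the rightmost maximizing path. Obtain $\omega^t$ from $\omega$ by resampling each weight independently with probability $1-e^{-t}$. A superscript $t$ means that an object is evaluated in $\omega^t$.

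### Previous results

Building on Chatterjee [Ch], Ganguly and Hammond [GH] showed that geodesics in Brownian last passage percolation pass from stability to chaos at $t=n^{-1/3+o(1)}$. Bhatia [Bh] recently removed the $o(1)$. For our models, Ahlberg, Deijfen and Sfragara [ADS] showed that $\operatorname{Corr}(T_n,T_n^t)\to1$ when $t\ll n^{-1/3}$, and that $\mathbb E|\gamma_n\cap\gamma_n^t|=o(n)$ when $t\gg n^{-1/3}$. These arguments bound the overlap by $O(n^{2/3}/t)$. The covariance is essentially the integral of the overlap over later times, so this bound does not give decorrelation.

The best previous result on decorrelation is due to Ahlberg, Hillairet and Toropova [AHT]. For geometric weights, under a noise that resamples the bits of a Bernoulli encoding of each weight, they proved decorrelation for $t\gg1/\log n$. In their Section 7 they ask for decorrelation for all $t\gg n^{-1/3}$. They also ask for noise sensitivity under resampling of sites, which was open even for fixed $t$, for both geometric and exponential weights. The analogous Brownian problem is recorded as open in [GGH] and [Bh].

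### New results

**Theorem 1.** There are constants $C,\lambda_0$, depending only on the weight law, such that whenever $t\le1$ and $\lambda:=tn^{1/3}\ge\lambda_0$,
$$
\frac{(\log\lambda)^{-C}}{\lambda}\le\operatorname{Corr}(T_n,T_n^t)\le\frac{e^{C(\log\log\lambda)^2}}{\lambda},
$$
$$
\frac{(\log\lambda)^{-C}}{\lambda^2}\le\frac{\mathbb E|\gamma_n\cap\gamma_n^t|}{n}\le\frac{e^{C(\log\log\lambda)^2}}{\lambda^2}.
$$

The error factors depend only on $\lambda$, so the threshold is located with no loss in $n$. Let $\mathcal L_n$ be the rescaled field of passage times, which converges in law to the directed landscape [DOV, DV].

**Corollary 2.**

1. $\operatorname{Corr}(T_n,T_n^{t_n})\to0$ if and only if $t_nn^{1/3}\to\infty$.
2. $(\mathcal L_n,\mathcal L_n^{t_n})$ converges to a pair of independent directed landscapes if and only if $t_nn^{1/3}\to\infty$.
3. The upper bound on the correlation in Theorem 1 holds for every coupling $(\omega,\omega')$ of two environments in which the pairs $(\omega_v,\omega'_v)$ are i.i.d. with maximal correlation at most $e^{-t}$. This includes the bit resampling of [AHT].

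We do not treat the Brownian model.

### Method

Ganguly, Ginsburg and Himwich [GGH] bound the influence of a thin strip by applying the Efron–Stein inequality to boxes of size $m\times m^{2/3}$. Each box contributes $m^{2/3}$ times the probability that the geodesic visits it. We apply their idea to a *conditional expectation* of the passage time. Each box then contributes $m^{2/3}$ times the probability that *two* conditionally independent geodesics visit it (Proposition 5.1). A similar squaring occurs in [AGMT].

We use this inequality twice. Cut the rows into blocks of height about $t^{-3}$. First, the part of the spectrum that survives the noise meets few blocks, because two geodesics that come close must overlap (Proposition 5.2). Second, very little of the spectrum meets few blocks (Proposition 5.4).

The two-step plan and the use of empty annuli follow Garban, Pete and Schramm [GPS]. The random walk comparisons come from [CP, BBS]. As in [Bh], we exploit the fact that a fixed noise becomes more subcritical at smaller scales.

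## 2. Preliminaries

### Coordinates

The *site* $(k,z)$ is the vertex $(z+k,k)$. We call $k$ its row and $z$ its position. The *slab* $(a,b]$ consists of rows $a+1,\dots,b$.

A path across this slab from $x$ to $y$ is an up-right path from the vertex $(x+a,a+1)$ to the vertex $(y+b,b)$. We record it by setting $\pi(a)=x$ and letting $\pi(k)$ be the position of its last site in row $k$. Then $\pi(k)+k$ is nondecreasing, and in row $k$ the path occupies positions $\pi(k-1)-1,\dots,\pi(k)$.

Let $T_{a,b}(x,y)$ be the maximal weight of such a path, or $-\infty$ if there is none. Thus $T_n=T_{0,n}(1,0)$. Put $\varsigma^2=\operatorname{Var}\omega_v$, $\rho=\mathbb E\omega_v+\varsigma$, and
$$
L_{a,b}(x,y)=T_{a,b}(x,y)-2\rho(b-a)-\rho(y-x).
$$
For $a<k<b$,
$$
L_{a,b}(x,y)=\max_z\,[L_{a,k}(x,z)+L_{k,b}(z,y)].\tag{1}
$$

The pointwise maximum and minimum of two paths have the same total weight as the two paths. So there is a rightmost maximizing path, and *geodesic* always means this path. For the same reason:

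- restrictions of geodesics are geodesics, and geodesics are monotone in their endpoints;
- $\pi(k)$ is the largest maximizer in (1);
- $L(x,z')-L(x,z)$ is nondecreasing in $x$ for $z<z'$, wherever both terms are finite.

### Known inputs

We use three facts about the models.

**(A) One-point bounds** [J, BDMMZ, LR]. For $1\le u\le h^{1/4}$,
$$\mathbb P(|T_h-2\rho h|\ge uh^{1/3})\le Ce^{-cu}.$$
Also $\operatorname{Var}T_h\ge ch^{2/3}$.

**(B) Stationary pairs** [FS, GJR]. Let $\nu_\mu$ be the law of mean $\rho+\mu$ in the same family as the weights. Let $\alpha,\sigma$ be independent i.i.d. sequences from this family with $\mathbb E\alpha_i>\mathbb E\sigma_i$. Let $Y$ be the stationary solution of $Y_i=\sigma_i+(Y_{i-1}-\alpha_i)^+$, and set
$$
D(\alpha,\sigma)_i=\sigma_i+(\alpha_i-Y_{i-1})^+,\qquad R(\alpha,\sigma)_i=\alpha_i\wedge Y_{i-1}.
$$
Burke's theorem says that $(D,R)$ has the law of $(\alpha,\sigma)$, and that $(D_i)_{i\le p}$ is independent of $Y_p$.

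For small $\mu>0$, a *$\mu$-pair* is a pair of walks $(G^-,G^+)$ indexed by $\mathbb Z$, with increments $\sigma_i-\rho$ and $D(\alpha,\sigma)_i-\rho$, where $\sigma_i\sim\nu_{-\mu}$ and $\alpha_i\sim\nu_\mu$. If a $\mu$-pair is independent of $\omega$, then the functions
$$z\mapsto\max_x\,[G^\pm(x)+L_{a,b}(x,z)]$$
again form a $\mu$-pair. Indeed, a row $\omega$ of weights acts on uncentered increments by $D(\cdot,\omega)$. The claim therefore follows from Burke's theorem and the deterministic identity of [FS, Section 4],
$$D(D(\alpha,\sigma),\omega)=D\big(D(\alpha,R(\sigma,\omega)),D(\sigma,\omega)\big).$$

We note two consequences. First, the increments of $G^+-G^-$ are nonnegative with mean $2\mu$. By memorylessness, each is nonzero with probability $O(\mu)$. Second, for any interval $V=[p,p']$:

$(\ast)$ The increments of $G^+$ to the left of $V$, the increments of both walks in $V$, and the increments of $G^-$ to the right of $V$ are three independent families.

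This holds because the middle family is a function of $Y_p$ and $(\alpha_i,\sigma_i)_{p<i\le p'}$.

**(C) Exit points** ([EJS] for exponential weights, [GJR] for geometric weights). Let $|\mu|\le c$. Let $G$ be a two-sided walk, independent of $\omega$, with steps distributed as $\nu_\mu$ shifted by $-\rho$. Put $\psi(\mu)=1-\varsigma^2/(\varsigma+\mu)^2$. For $1\le u\le h^{1/4}$, with probability at least $1-Ce^{-cu^3}$, all maximizers of $x\mapsto G(x)+L_{a,a+h}(x,y)$ lie within $uh^{2/3}$ of $y+\psi(\mu)h$.

The cited bounds are stated in a quadrant. They apply here because, by Burke's theorem, the half-plane process restricted to a quadrant is the stationary quadrant process. Note that $\psi(0)=0$ and $\psi'(0)>0$.

### Conventions

Throughout, $r$ is a sufficiently large parameter.

- $A\preceq B$ means $A\le r^CB$.
- A quantity is *negligible*, written $\mathrm{neg}$, if it is at most $C\exp(-cr^{3/2})$. An event is *likely* if its complement has negligible probability. An intersection of $e^{O(r)}$ likely events is likely.
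- A *window at scale $h$* is an integer interval of length $O(rh^{2/3})$.
- A hypothesis $h\ge r^C$ is imposed with $C$ sufficiently large. Constants in a conclusion may depend on the constants implicit in the hypotheses.

## 3. Static estimates

**Lemma 3.1.** Let $h\ge r^C$, let $W$ be a window at scale $h$, and write $L=L_{a,a+h}$.

(a) Let $\mu=C'rh^{-1/3}$ with $C'$ large. There is a $\mu$-pair $G^\pm$, a function of the weights in the slab and of independent auxiliary randomness, for which it is likely that
$$
G^-(z')-G^-(z)\le L(x,z')-L(x,z)\le G^+(z')-G^+(z)
$$
for all $x\in W$ and all $z<z'$ in $W$.

(b) Let $1\le d=O(rh^{2/3})$ and $h^{2/3}/d\le e^{O(r)}$. It is likely that $|L(x,y)-L(x',y')|\le r^2\sqrt d$ for all points of $W$ with $|x-x'|,|y-y'|\le d$.

(c) It is likely that $|L|\le r^3h^{1/3}$ on $W\times W$.

*Proof.* (a) Take an independent $\mu$-pair $G_0^\pm$ and set $G^\pm(z)=\max_x[G_0^\pm(x)+L(x,z)]$. The largest maximizer $x^\pm(z)$ is nondecreasing in $z$. By (C) at the two ends of $W$, it is likely that $x^-(z)\le\min W$ and $x^+(z)\ge\max W$ for all $z\in W$. Then
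$$
L(x,z')-L(x,z)\le L(x^+(z),z')-L(x^+(z),z)\le G^+(z')-G^+(z).
$$
The lower bound follows in the same way, using $x^-(z')$.

(b) We have $\mu d\le Cr^{3/2}\sqrt d$. By Bernstein's maximal inequality, it is likely that $G^\pm$ oscillate by at most $Cr^{3/2}\sqrt d$ on a given interval of length $2d$. A union bound over $e^{O(r)}$ intervals controls the dependence on $y$. Rotating the lattice by $180^\circ$ controls the dependence on $x$.

(c) Use (A) with $u=r^2$ at one pair of points, and (b) with $d$ of order $rh^{2/3}$. ∎

Now take two disjoint slabs of the same height $h\ge r^C$, and a window $W$ at scale $h$. Their *profiles* are the functions
$$
F(z)=L_{a,a+h}(x,z)+L_{b,b+h}(z,y),\qquad z\in W,
$$
indexed by $x,y\in W$. A point $z$ is a *$\kappa$-maximizer* of $F$ if $F(z)\ge\max_WF-\kappa$.

Apply Lemma 3.1(a) to the first slab and to the rotated second slab. This gives independent $\mu$-pairs $G^\pm$ and $\widetilde G^\pm$. Put
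$$U^\pm(z)=G^\pm(z)+\widetilde G^\mp(-z).$$
It is likely that the increments of every profile lie between those of $U^-$ and $U^+$. The walks $U^\pm$ inherit $(\ast)$. The increments of $U^+-U^-$ are nonnegative, have mean $4\mu$, and are nonzero with probability $O(\mu)$.

**Lemma 3.2.** Let $1\le w\le h^{2/3}$ with $h^{2/3}/w\le e^{O(r)}$, and let $\kappa\preceq\sqrt w$. Let $V=[p,p']$ have length $O(w)$, and suppose its $h^{2/3}$-neighborhood lies in $W$. There is an event $\mathcal E(V)$, determined by $U^\pm$, such that:

- $\mathbb P(\mathcal E(V))\preceq wh^{-2/3}$;
- $\mathcal E(V)$ is independent of the increments of $U^\pm$ in $V$;
- outside a negligible event, $\mathcal E(V)$ occurs whenever $V$ contains a $\kappa$-maximizer of some profile.

*Proof.* By Lemma 3.1(b), it is likely that whenever $V$ contains a $\kappa$-maximizer of a profile, $p$ and $p'$ are $K$-maximizers of it, where $K=\kappa+Cr^2\sqrt w$. So the third property holds for
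$$
\mathcal E(V)=\{U^-(p'+u)-U^-(p')\le K\text{ and }U^+(p-u)-U^+(p)\le K\text{ for all }0\le u\le h^{2/3}\}.
$$
By $(\ast)$, the second property holds, and the two conditions in this event are independent.

Each condition concerns a walk $Z_u$ with steps $\xi^--\xi^+$, where $\xi^\pm\sim\nu_{\pm\mu}$ are independent. For some $\theta\asymp\mu$, the process $e^{\theta Z_u}$ is a martingale. By memorylessness, the overshoot of $Z$ above $K$ has a uniform exponential tail. Optional stopping therefore gives
$$\mathbb P(\sup Z>K)\ge e^{-\theta K}(1-C\theta).$$
The supermartingale $e^{\theta Z_u/2}$ shows that $Z$ is positive at some time after $h^{2/3}$ with probability at most $e^{-c\mu^2h^{2/3}}\le e^{-cr^2}$. Hence each condition has probability at most $C\mu(K+1)+e^{-cr^2}\preceq\sqrt w\,h^{-1/3}$. ∎

The next lemma is a standard chaining estimate, as in [BSS].

**Lemma 3.3.** Let $r^C\le h\le H\le e^{O(r)}h$, and let $W$ be a window at scale $H$. It is likely that every geodesic across $(a,a+H]$ with endpoints in $W$ satisfies
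$$|\pi(k)-\pi(k')|\le Crh^{2/3}\quad\text{whenever }|k-k'|\le h.$$

*Proof.* First consider a slab of height $s\ge u^C$, with middle level $k$, and fixed endpoints with $|x-y|\le u^2s^{2/3}$. We claim that
$$
|\pi(k)-(x+y)/2|\le5us^{2/3}\tag{2}
$$
except with probability $Ce^{-cu^3}$.

Choose $\mu$ with $\psi(\mu)s=x-y$, and take $G$ as in (C). Let $y'=y+\lceil2us^{2/3}\rceil$, let $x'$ maximize $G(\cdot)+L(\cdot,y')$, and let $\pi'$ be the geodesic from $x'$ to $y'$. Apply (C) to the whole slab and, by stationarity, to its upper half. With the stated probability, $x'\ge x$ and $\pi'(k)\le(x+y)/2+5us^{2/3}$. Monotonicity gives the upper bound in (2). The lower bound is symmetric.

Now bisect $(a,a+H]$ repeatedly. The intervals of generation $j$ have length about $H_j=2^{-j}H$, and we stop when $H_j\le h^{2/3}$. In generation $j$, apply (2) with $u=r+j$ to every interval and to all permitted endpoints on a grid of mesh $\lceil H_j^{2/3}\rceil$ within $r^2H^{2/3}$ of $W$. This is allowed because $u=O(r+\log h)$. There are $e^{O(u)}$ cases, so the total failure probability over all $j$ is negligible. Monotonicity extends (2) to endpoints off the grid, with a larger constant.

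Let $\Delta_j$ be the largest displacement of $\pi$ over an interval of generation $j$. Inductively,
$$\Delta_{j+1}\le\tfrac12\Delta_j+C(r+j)H_j^{2/3},\qquad\text{so}\qquad\Delta_j\le C'(r+j)H_j^{2/3}.$$
This bound also keeps all endpoints in the permitted range.

Sum over the generations with $H_j\le2h$, the first of which has $j=O(r)$. Within intervals of the last generation, use the monotonicity of $\pi(k)+k$. ∎

For $J=(k-H,k+H]$, define
$$
\mathcal N(J,W)=\{\pi(k):\pi\text{ is a geodesic across }J\text{ with both endpoints in }W\}.
$$
This set depends only on the weights in $J$.

**Lemma 3.4.** Let $I=(k-h,k+h]$, where $r^C\le h\le H/2$ and $H\le e^{O(r)}h$. Let $W$ be a window at scale $H$, and let $V$ be an interval of length at most $h^{2/3}$. There is an event $\mathcal E$, depending only on the weights in $J\setminus I$ and on auxiliary randomness, such that
$$
\mathbb P(\mathcal E)\preceq(h/H)^{2/3},\qquad\mathbb P\big(\{\mathcal N(J,W)\cap V\ne\emptyset\}\setminus\mathcal E\big)=\mathrm{neg}.
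$$

*Proof.* Fix $z_0\in V$. By Lemma 3.3 we may assume that $z_0$ is within $O(rH^{2/3})$ of $W$. Consider the profiles of the two slabs forming $J\setminus I$, on a sufficiently large window $W'\supset W$ at scale $H$.

Suppose a geodesic from $x$ to $y$ has $\pi(k)\in V$, and let $F$ be the profile indexed by $x,y$. We work on the likely events of Lemmas 3.1 and 3.3. Then $|\pi(k\pm h)-z_0|\le Crh^{2/3}$. Splitting $\pi$ at the levels $k\pm h$ and using Lemma 3.1(b) and (c) gives
$$L_{k-H,k+H}(x,y)\le F(z_0)+r^Ch^{1/3}.$$
On the other hand, for every $z\in W'$,
$$L_{k-H,k+H}(x,y)\ge F(z)+L_{k-h,k+h}(z,z)\ge F(z)-r^Ch^{1/3},$$
by Lemma 3.1(c) in $e^{O(r)}$ windows at scale $h$. So $z_0$ is a $2r^Ch^{1/3}$-maximizer of $F$. Apply Lemma 3.2 with $w=h^{2/3}$. ∎

## 4. Geodesics under small noise

Write the Hoeffding decomposition of a function of finitely many weights as $f=\sum_Sf_S$, where $S$ ranges over sets of sites. Let $Q$ be the measure on nonempty sets given by $Q(S)=\|f_S\|_2^2$. Let $E_Z$ denote integration over the weights in $Z$, and let $P_tf=\mathbb E[f(\omega^t)\mid\omega]$. Then
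$$
E_Zf=\sum_{S\cap Z=\emptyset}f_S,\qquad P_tf=\sum_Se^{-t|S|}f_S,
$$
and
$$
\Gamma(t):=\operatorname{Cov}(f,f^t)=\sum_Se^{-t|S|}Q(S).
$$
These operators commute, preserve positivity, and are contractions on $L^2$. Two copies of $\omega^t$ that are conditionally independent given $\omega$ have the joint law of $(\omega,\omega^{2t})$.

The following is a form of the covariance–overlap relation of [Ch, ADS].

**Lemma 4.1.** Let $f$ be a passage time with geodesic $\gamma$. Then $\sum_S|S|Q(S)\le C|\gamma|$. For $t\le2$,
$$
\mathbb E|\gamma\cap\gamma^t|\le C\sum_S|S|e^{-t|S|}Q(S).
$$

*Proof.* Let $v$ lie on some admissible path. As a function of $\omega_v$, the passage time is a constant plus $(\omega_v-a)^+$. Here $a\ge0$ depends on the other weights and is an integer in the geometric case. Moreover,
$$\{\omega_v>a\}\subset\{v\in\gamma\}\subset\{\omega_v\ge a\}.$$
If $\xi$ is an independent weight, then
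$$
\sum_{S\ni v}e^{-t|S|}Q(S)=e^{-t}\,\mathbb E\operatorname{Cov}_\xi\big((\xi-a)^+,(\xi-a^t)^+\big).
$$
For $a\le a'$, memorylessness gives
$$
\operatorname{Cov}\big((\xi-a)^+,(\xi-a')^+\big)=\mathbb P(\xi\ge a')\big[\mathbb E\xi^2+(a'-a)\mathbb E\xi-\mathbb P(\xi\ge a)(\mathbb E\xi)^2\big].
$$
This is at least $\varsigma^2\mathbb P(\xi\ge a')$. When $a=a'$, it is at most $C\mathbb P(\xi>a)$. Sum over $v$. ∎

**Lemma 4.2.** Let $I=(k-h,k+h]$ with $h\ge r^C$, and let $W$ be a window at scale $h$. Let $1\le d\le h^{2/3}$ with $h^{2/3}/d\le e^{O(r)}$. Except with probability
$$r^Cth^{1/3}(h^{2/3}/d)^3+\mathrm{neg},$$
every point of $\mathcal N^t(I,W)\cap W$ is a $12r^2\sqrt d$-maximizer of an $\omega$-profile of the two halves of $I$.

*Proof.* For fixed endpoints in $W$ and either half of $I$, Lemma 4.1 gives
$$\mathbb E(L-L^t)^2\le2t\sum_S|S|Q(S)\le Cth.$$
Apply Chebyshev's inequality at level $\sqrt d$ to all pairs of endpoints on a grid of mesh $\lfloor d\rfloor$. Together with Lemma 3.1(b), this gives $|L-L^t|\le3r^2\sqrt d$ on $W\times W$ for both halves, with the stated probability. Corresponding profiles then differ by at most $6r^2\sqrt d$. ∎

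We next show that old and new geodesics rarely pass close to each other at a given level without meeting there. We begin with one scale of distances.

**Lemma 4.3.** Let $I,W$ be as in Lemma 4.2, and let $V$ be an interval of length at most $h^{2/3}$ whose $10h^{2/3}$-neighborhood lies in $W$. Let $w$ be a positive integer, and put $\beta=wh^{-2/3}$. Assume $e^{-O(r)}\le\beta\le1$ and $th^{1/3}\le\beta^5$. Then
$$
\mathbb P\big(\exists\,v\in\mathcal N(I,W)\cap V,\ v'\in\mathcal N^t(I,W):\ w\le|v-v'|<2w\big)\preceq\beta^{1/4}.
$$

*Proof.* Negligible events may be discarded, since $\beta\ge e^{-O(r)}$. Let $U^\pm$ be the walks associated with the two halves of $I$ in $\omega$. Here $\mu\asymp r\beta^{1/2}w^{-1/2}$.

Write $\{v,v'\}=\{z,z'\}$ with $z<z'$, and put $g=\lceil w/2\rceil$. For one of $O(1/\beta)$ values of $p\in g\mathbb Z$,
$$z\in[p-2w,p],\qquad z'\in[p+g,p+2w].$$
Let $V_p=[p-2w,p+2w]$.

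We show that, outside one event of probability $\preceq\beta^{1/2}$, this forces both $\mathcal E(V_p)$ from Lemma 3.2 and an event $\mathcal M_p$. The event $\mathcal M_p$ will depend only on the increments of $U^\pm$ in $V_p$, and will have probability $\preceq\beta^{1/4}$. By independence, the sum over $p$ is then $\preceq\beta^{-1}\cdot\beta\cdot\beta^{1/4}$, as required.

*Case 1: $w\le\beta^{-1/2}$.* Then $h\le\beta^{-9/4}$. Only $O(h^2)$ sites are relevant, so the probability that any is resampled is at most $Cth^2\le C\beta^{1/2}$.

If none is resampled, then $z$ and $z'$ are the largest maximizers of two $\omega$-profiles $F$ and $F'$. In particular $\mathcal E(V_p)$ occurs. Also
$$F(z')-F(z)<0\le F'(z')-F'(z),$$
so $U^+-U^-$ is not constant on $V_p$. Let $\mathcal M_p$ be this last event. Its probability is at most $C\mu w\le Cr\beta^{1/4}$.

*Case 2: $w>\beta^{-1/2}$.* Apply Lemma 4.2 with $d=\beta^{1/2}w=\beta^{3/2}h^{2/3}$. Except with probability $\preceq\beta^{1/2}$, both $z$ and $z'$ are $\kappa$-maximizers of $\omega$-profiles, where $\kappa=12r^2\beta^{1/4}\sqrt w$. So $\mathcal E(V_p)$ occurs.

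If $U^+-U^-$ increases by at most $\kappa$ across $V_p$, then $U^-(z)$ and $U^-(z')$ are both within $2\kappa$ of $\max_{V_p}U^-$. We may therefore take $\mathcal M_p$ to be the event that the increase exceeds $\kappa$, or that
$$
\Big|\max_{[p+g,\,p+2w]}U^--\max_{[p-2w,\,p]}U^-\Big|\le2\kappa.
$$
By Markov's inequality, the first alternative has probability at most $C\mu w/\kappa\le C\beta^{1/4}$. The difference of maxima equals $U^-(p+g)-U^-(p)$ plus an independent variable. By the Kolmogorov–Rogozin inequality, the second alternative has probability at most $C(\kappa+1)/\sqrt g\preceq\beta^{1/4}$. ∎

**Lemma 4.4.** Let $J=(k-\ell,k+\ell]$ with $\ell\ge r^C$, let $W$ be a window at scale $\ell$, and let $t\le\ell^{-1/3}$. Uniformly in $\eta\in(0,1)$,
$$
\mathbb P\big(\exists\,v\in\mathcal N(J,W),\ v'\in\mathcal N^t(J,W):\ 0<|v-v'|\le\eta\ell^{2/3}\big)\preceq\eta^{1/50}.
$$

*Proof.* We may assume that $\eta$ is small. Fix a power of two $w$ with $1\le w\le\eta\ell^{2/3}$, and consider pairs with $w\le|v-v'|<2w$. Put
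$$
\varepsilon=w\ell^{-2/3},\qquad h=\lfloor\varepsilon^{11/8}\ell\rfloor,\qquad r_w=r+\log(1/\varepsilon).
$$
Then $\beta=wh^{-2/3}\asymp\varepsilon^{1/12}$ and $th^{1/3}\le\varepsilon^{11/24}\le\beta^5$. Also $h\ge\ell^{1/12}/2$. So the preceding lemmas apply with $r_w$ in place of $r$.

By Lemma 3.3, in both environments it is likely that all the geodesics stay in a window at scale $\ell$, and that they move by $O(r_wh^{2/3})$ within $I=(k-h,k+h]$. Cover that window by $O(r_w(\ell/h)^{2/3})$ intervals $V$ of length at most $h^{2/3}$.

If $v\in V$, then, outside a negligible event, the event $\mathcal E$ of Lemma 3.4 occurs. The restrictions of the two geodesics to $I$ also realize the event of Lemma 4.3, for a window at scale $h$ around $V$. These two events are independent, because they depend on disjoint sets of rows.

Summing over $V$ bounds the probability at this scale by $r_w^C\varepsilon^{1/48}$. Now sum over $w$. ∎

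The next proposition says that $\omega$ determines a short list of sites which, with good probability, catches all the new geodesics.

**Proposition 4.5.** There is an integer $A$ with the following property. Let $J=(k-\ell,k+\ell]$ with $\ell\ge r^A$, let $W$ be an interval of length at most $r\ell^{2/3}$, and let $t\le r^{-A}\ell^{-1/3}$. Then there is a set $\mathcal A$, determined by the weights $\omega$ in $J$, such that
$$|\mathcal A|\le r^C\qquad\text{and}\qquad\mathbb P\big(\mathcal N^t(J,W)\subset\mathcal A\big)\ge\tfrac12.$$

*Proof.* Write $\mathcal N^t=\mathcal N^t(J,W)$. Put $\eta=r^{-a}$, with $a$ chosen below, and $d=\lfloor\eta\ell^{2/3}\rfloor$. By Lemma 3.3, some window at scale $\ell$ is likely to contain $\mathcal N^t$. Divide it into intervals of length $d$.

Let $\mathcal C(\omega)$ consist of those intervals that contain a $12r^2\sqrt d$-maximizer of an $\omega$-profile of the halves of $J$. The profiles are taken on a larger window, so that Lemma 3.2 applies. That lemma gives $\mathbb E|\mathcal C|\le r^{C_1}$. The exponent $C_1$ does not depend on $a$, because the lemma is uniform over $\eta\ge e^{-r}$.

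Hence $|\mathcal C|\le10r^{C_1}$ with probability at least $0.9$. If $A$ is large in terms of $a$, Lemma 4.2 shows that $\mathcal C$ covers $\mathcal N^t$ with probability at least $0.9$.

For each interval $V$, let $z_V$ be the first point of $V$ that maximizes $\mathbb P(z\in\mathcal N^t\mid\omega)$. Set $\mathcal A=\{z_V:V\in\mathcal C\}$ if $|\mathcal C|\le10r^{C_1}$, and $\mathcal A=\emptyset$ otherwise. Put
$$p_V=\mathbb P\big(\mathcal N^t\cap V\not\subset\{z_V\}\mid\omega\big).$$

Let $\mathcal N',\mathcal N''$ be copies of $\mathcal N^t$ that are conditionally independent given $\omega$. Let $\zeta(\omega)$ be the conditional probability that some $v\in\mathcal N'$ and $v'\in\mathcal N''$ satisfy $0<|v-v'|\le d$. With conditional probability $p_V$, the set $\mathcal N'$ contains a point $v\in V\setminus\{z_V\}$. For each such $v$,
$$
\mathbb P(\mathcal N''\cap V\not\subset\{v\}\mid\omega)\ge\max\big\{\mathbb P(z_V\in\mathcal N''\mid\omega),\ p_V-\mathbb P(v\in\mathcal N''\mid\omega)\big\}\ge p_V/2.
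$$
Thus $p_V^2\le2\zeta$ for every $V$. Lemma 4.4 at time $2t$ gives $\mathbb E\zeta\le r^{C_2}\eta^{1/50}$. Therefore
$$
\mathbb P(\mathcal N^t\not\subset\mathcal A)\le0.2+10r^{C_1}\big(2r^{C_2-a/50}\big)^{1/2},
$$
which is at most $1/2$ when $a$ is large. ∎

We may enlarge $A$ freely.

## 5. The spectrum at the scale of blocks

Let $f=L_{0,n}(x,y)$ with $|x|,|y|=O(n^{2/3})$, and let $\gamma$ be its geodesic. Lemma 3.1(c), used for all large $r\le n^c$, and the trivial bound $\|f\|_8\le Cn^2$ give
$$\|f\|_4\le Cn^{1/3}.\tag{3}$$

Let $r^C\le m\le n\le e^{O(r)}m$. Divide $(0,n]$ into $N\asymp n/m$ slabs $M_j=(k_{j-1},k_j]$, called *blocks*, with heights in $[m,2m]$. Let $X(S)$ be the number of blocks met by $S$.

Divide $\mathbb Z$ into intervals of length $\lfloor m^{2/3}\rfloor$, called *cells*. By Lemma 3.3, it is likely that $\gamma$ stays in a fixed family of $O(rN^{2/3})$ cells, which we call *central*.

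Put $\chi_{j,V}=\mathbf 1\{\gamma(k_j)\in V\}$. For an operator $\mathsf T$ of the form $P_s$ or $E_Z$, define
$$
\Phi_j(\mathsf T)=\sum_{\text{cells }V}\|\mathsf T\chi_{j,V}\|_2^2.
$$
This is the probability that two conditionally independent geodesics occupy the same cell at level $k_j$. The noncentral cells contribute a negligible amount to it.

### The box inequality

**Proposition 5.1.**
$$\|(1-E_{M_j})\mathsf Tf\|_2^2\preceq m^{2/3}\Phi_j(\mathsf T)+\mathrm{neg}\cdot n^{2/3}.$$

*Proof.* Divide $M_j$ into boxes: one for each central cell $V$, consisting of the sites with position in $V$, and one for all remaining sites. The Efron–Stein inequality gives
$$
\|(1-E_{M_j})\mathsf Tf\|_2^2\le\sum_B\|\mathsf T(f-E_Bf)\|_2^2.\tag{4}
$$

Let $\omega^B$ be $\omega$ with the box $B$ resampled. If $f(\omega)>f(\omega^B)$, then $\gamma(\omega)$ meets $B$. By (3) and symmetry, the outer box therefore contributes $\mathrm{neg}\cdot n^{2/3}$.

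Now let $B$ correspond to a central cell $V$. By Lemma 3.3, it is likely that if $\gamma$ meets $B$, then $x'=\gamma(k_{j-1})$ and $y'=\gamma(k_j)$ lie within $Crm^{2/3}$ of $V$. Keep $\gamma$ outside $M_j$ and reoptimize it inside. By Lemma 3.1(c), it is then likely that
$$
f(\omega)-f(\omega^B)\le L_{k_{j-1},k_j}(x',y';\omega)-L_{k_{j-1},k_j}(x',y';\omega^B)\le Cr^3m^{1/3}.
$$

Let $\chi_V^+$ be the sum of $\chi_{j,V'}$ over the $O(r)$ cells $V'$ within distance $Crm^{2/3}$ of $V$. Exchanging the two environments, we find that outside a negligible event
$$
|f(\omega)-f(\omega^B)|\le Cr^3m^{1/3}\big(\chi_V^+(\omega)+\chi_V^+(\omega^B)\big).
$$
Average over the resampled weights. By (3),
$$
|f-E_Bf|\le Cr^3m^{1/3}(\chi_V^++E_B\chi_V^+)+e_B,\qquad\|e_B\|_2\le\mathrm{neg}\cdot n^{1/3}.
$$
Since $\mathsf T$ preserves positivity and commutes with $E_B$,
$$
\|\mathsf T(f-E_Bf)\|_2\le2Cr^3m^{1/3}\|\mathsf T\chi_V^+\|_2+\mathrm{neg}\cdot n^{1/3}.
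$$
Insert this in (4), and use $\sum_V\|\mathsf T\chi_V^+\|_2^2\le Cr^2\Phi_j(\mathsf T)$. ∎

### Geodesics that come close must overlap

**Proposition 5.2.** Let $r$ be an integer, and suppose
$$
\ell\ge r^{3A},\qquad s\le r^{-3A}\ell^{-1/3},\qquad m=2(r^2+1)\ell.\tag{5}
$$
Then
$$\sum_j\Phi_j(P_s)\preceq m^{-1}\,\mathbb E|\gamma\cap\gamma^{2s}|+\mathrm{neg}.$$

*Proof.* Fix $j$ and a central cell $V$. Let $W_V$ be the $Crm^{2/3}$-neighborhood of $V$, which has length at most $r^3\ell^{2/3}$. By Lemma 3.3, it is likely that if $\gamma^s(k_j)\in V$, then $\gamma^s(k)\in W_V$ for all $k_{j-1}\le k\le k_j$.

Fix an offset $o\in\{0,\dots,2\ell-1\}$, and consider the levels
$$\mathcal K_o=\{k_{j-1}+o+(2i-1)\ell:1\le i\le r^2\}.$$
The slabs $J_k=(k-\ell,k+\ell]$, for $k\in\mathcal K_o$, are disjoint and lie in $M_j$. Proposition 4.5, with $r^3$ in place of $r$, provides a set $\mathcal A_{k,V}$ for each of them.

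The events $\{\mathcal N^s(J_k,W_V)\subset\mathcal A_{k,V}\}$ are independent, and each has probability at least $1/2$. So at least one occurs, except with the negligible probability $2^{-r^2}$.

Writing $q_{k,z}=\mathbb P(\gamma^s(k)=z\mid\omega)$, we obtain
$$
P_s\chi_{j,V}\le\sum_{k\in\mathcal K_o}\ \sum_{z\in\mathcal A_{k,V}\cap W_V}q_{k,z}+e,
$$
where $0\le e\le1$ and $\mathbb Ee$ is negligible. The double sum has at most $r^C$ terms, and each $z$ belongs to $O(r)$ of the sets $W_V$. Square, apply Cauchy–Schwarz, and sum over $V$:
$$
\Phi_j(P_s)\preceq\sum_{k\in\mathcal K_o}\sum_z\mathbb Eq_{k,z}^2+\mathrm{neg}=\sum_{k\in\mathcal K_o}\mathbb P\big(\gamma(k)=\gamma^{2s}(k)\big)+\mathrm{neg}.
$$
The sets $\mathcal K_o$ are disjoint. Average over $o$ and sum over $j$. ∎

### Little of the spectrum meets few blocks

**Lemma 5.3.** Every nonempty set $\mathcal X\subset\mathbb Z$ of size at most $K$ contains a point $j$ such that the distances $|p-j|$, for $p\in\mathcal X\setminus\{j\}$, meet at most $C(1+\log K)$ of the intervals $[2^i,2^{i+1})$.

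*Proof.* Let $B(j,R)=\{p\in\mathcal X:|p-j|\le R\}$. Start with any $j_0\in\mathcal X$ and $R_0=\infty$. Given $j_i$ and $R_i$, let $j'$ be a point of $B(j_i,R_i/4)$ farthest from $j_i$, and put $d_i=|j'-j_i|$. Stop if $d_i=0$.

Otherwise put $R_{i+1}=d_i/3$. The balls of this radius about $j_i$ and $j'$ are disjoint subsets of $B(j_i,R_i)$. Let $j_{i+1}$ be the center of the one with fewer points.

The procedure stops after at most $\log_2K$ steps, at a point $j$. Since $d_{i+1}\le d_i/12$, we have $|j-j_i|\le2d_i\le R_i/2$ for all $i$.

Given $p\ne j$, let $i$ be the last index with $p\in B(j_i,R_i)$. If $|p-j_i|>4d_i$, then $R_i/4<|p-j_i|\le R_i$, so $|p-j|\in[R_i/8,2R_i]$. Otherwise $i$ is not the final index, and $R_{i+1}/2\le|p-j|\le6d_i=18R_{i+1}$. So every distance is within a factor $18$ of one of the finite radii. ∎

**Proposition 5.4.** If $K\le r^{O(1)}$, then
$$Q(X\le K)\le e^{C(\log r)^2}N^{-1/3}n^{2/3}.$$

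*Proof.* For each $j$, put $I_i=(k_j-2^im,k_j+2^im]$ for $i\ge1$. Let $i_j$ be the largest $i$ with $I_i\subset(0,n]$, or $1$ if there is none. The *annuli* around $j$ are the sets $I_{i+1}\setminus I_i$ with $1\le i<i_j$. They are disjoint from $M_j$, and
$$2^{i_j}\ge c\,(1+\min(j,N-j)).$$

A block $M_p$ can meet the $i$th annulus only if $|p-j|\asymp2^i$. By Lemma 5.3, every nonempty $S$ with $X(S)\le K$ therefore meets some block $M_j$ while meeting at most $b=C\log r$ of the annuli around $j$.

Consequently,
$$
Q(X\le K)\le\sum_j\sum_ZQ(S\cap M_j\ne\emptyset,\ S\cap Z=\emptyset)=\sum_j\sum_Z\|(1-E_{M_j})E_Zf\|_2^2.\tag{6}
$$
Here $Z$ ranges over unions of all but at most $b$ of the annuli around $j$. Since $i_j=O(r)$, there are at most $r^{Cb}$ choices of $Z$.

We next bound $\Phi_j(E_Z)$. Let $J\setminus I$ be a run of consecutive annuli, where $I$ and $J$ have half-heights $h$ and $H$. Let $Z'$ be any set of sites disjoint from $J$. We claim that
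$$
\Phi_j(E_{J\setminus I}E_{Z'})\le r^C(h/H)^{2/3}\,\Phi_j(E_{Z'})+\mathrm{neg}.\tag{7}
$$

Fix a central cell $V$ and put $u=E_{Z'}\chi_{j,V}$. Let $\mathcal H=\{\mathcal N(J,W)\cap V\ne\emptyset\}$, where $W$ is a sufficiently large window at scale $H$ around $V$. This event depends only on the weights in $J$. By Lemma 3.3,
$$\mathbb E[u\mathbf 1_{\mathcal H^c}]=\mathbb P(\gamma(k_j)\in V,\ \mathcal H^c)=\mathrm{neg}.$$
Since $0\le u\le1$, the conditional Cauchy–Schwarz inequality gives
$$
\|E_{J\setminus I}u\|_2^2\le\mathbb E\big[E_{J\setminus I}(u^2)\,\mathbb P(\mathcal H\mid\omega_I)\big]+\mathrm{neg}.
$$
The event $\mathcal E$ of Lemma 3.4 is independent of $\omega_I$. Hence
$$\mathbb P(\mathcal H\mid\omega_I)\le\mathbb P(\mathcal E)+\mathbb P(\mathcal H\setminus\mathcal E\mid\omega_I),$$
and the last term has negligible mean. Thus $\|E_{J\setminus I}u\|_2^2\le r^C(h/H)^{2/3}\|u\|_2^2+\mathrm{neg}$. Summing over $V$ proves (7).

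The set $Z$ consists of at most $b+1$ runs, containing at least $i_j-1-b$ annuli in total. Apply (7) to the runs from the innermost outwards, and use $\Phi_j(\mathrm{Id})=1$. This gives
$$\Phi_j(E_Z)\le r^{Cb}\,2^{-2i_j/3}+\mathrm{neg}.$$
By (6) and Proposition 5.1,
$$
Q(X\le K)\le r^{Cb}m^{2/3}\sum_{j=1}^N(1+\min(j,N-j))^{-2/3}+\mathrm{neg}\cdot n^{2/3}.
$$
The sum is $O(N^{1/3})$, and $m^{2/3}N^{1/3}\le n^{2/3}N^{-1/3}$. The negligible term is absorbed because $N\le e^{O(r)}$. ∎

## 6. Proofs of the main results

### Theorem 1: upper bounds

We work with any $f$ as in Section 5. Put
$$
r=\lceil\log\lambda\rceil,\qquad\ell=\lceil r^{3A}t^{-3}\rceil,\qquad s=r^{-3A}\ell^{-1/3},\qquad m=2(r^2+1)\ell.
$$
For large $\lambda$, the hypotheses of Section 5 and (5) hold. Moreover,
$$4s\le t,\qquad m^{-1/3}\preceq s,\qquad\lambda^3\preceq N\le\lambda^3.$$

Apply Proposition 5.1, Proposition 5.2 and Lemma 4.1 in turn:
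$$
\begin{aligned}
\sum_SX(S)e^{-2s|S|}Q(S)&=\sum_j\|(1-E_{M_j})P_sf\|_2^2\\
&\preceq m^{-1/3}\,\mathbb E|\gamma\cap\gamma^{2s}|+\mathrm{neg}\cdot n^{2/3}\\
&\preceq\sum_Ss|S|e^{-2s|S|}Q(S)+\mathrm{neg}\cdot n^{2/3}.
\end{aligned}
$$
By (3), the terms with $s|S|>r^2$ contribute $\mathrm{neg}\cdot n^{2/3}$. So, for some constant $a$,
$$
\sum_SX(S)e^{-2s|S|}Q(S)\le r^a\,\Gamma(2s)+\mathrm{neg}\cdot n^{2/3}.
$$

Take $K=2r^a$, and split the sum defining $\Gamma(2s)$ according to whether $X\le K$. This gives
$$
\Gamma(2s)\le Q(X\le K)+\tfrac12\Gamma(2s)+\mathrm{neg}\cdot n^{2/3}.
$$
Proposition 5.4 and the monotonicity of $\Gamma$ now yield
$$
\Gamma(t)\le\Gamma(t/2)\le\Gamma(2s)\le e^{C(\log\log\lambda)^2}\lambda^{-1}n^{2/3}.\tag{8}
$$
Since $\operatorname{Var}T_n\ge cn^{2/3}$, this proves the upper bound on the correlation.

By Lemma 4.1, $\mathbb E|\gamma\cap\gamma^t|\le Ct^{-1}\Gamma(t/2)$. Together with (8) and $t^{-1}n^{2/3}=n/\lambda$, this proves the upper bound on the overlap.

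### Theorem 1: lower bounds

Keep $r=\lceil\log\lambda\rceil$, and let $u\in\{t,2t\}$. We claim that
$$n\lambda^{-2}\preceq\mathbb E|\gamma\cap\gamma^u|.\tag{9}$$

Suppose first that $u\le r^{-4A}$. Take $s=u/2$, $\ell=\lfloor r^{-9A}u^{-3}\rfloor$ and $m=2(r^2+1)\ell$. Then (5) holds, $m\le n$, and $N\preceq\lambda^3$. By Jensen's inequality and Cauchy–Schwarz over the central cells,
$$\Phi_j(P_s)\ge\sum_V\mathbb P(\gamma(k_j)\in V)^2\ge c\,r^{-1}N^{-2/3}.$$
Proposition 5.2 gives $mN^{1/3}\preceq\mathbb E|\gamma\cap\gamma^u|$, which implies (9).

Suppose instead that $u>r^{-4A}$. Then $n\lambda^{-2}=n^{1/3}t^{-2}\preceq n^{1/3}$. By Jensen's inequality and Lemma 3.3,
$$
\mathbb E|\gamma\cap\gamma^u|\ge\sum_{k=1}^n\sum_z\mathbb P(\gamma(k)=z)^2\ge c\,n^{1/3}/r.
$$
So (9) holds in this case too.

Taking $u=t$ gives the lower bound on the overlap. Finally, by Lemma 4.1,
$$
\Gamma(t)\ge\sum_St|S|e^{-2t|S|}Q(S)\ge ct\,\mathbb E|\gamma\cap\gamma^{2t}|\ge r^{-C}\lambda^{-1}n^{2/3}.
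$$
With (3), this gives the lower bound on the correlation. ∎

### Corollary 2

(1) Sufficiency follows from Theorem 1 and the monotonicity of $\Gamma$. For necessity, Lemma 4.1 shows that $|S|$ has mean at most $Cn^{1/3}$ under the probability measure $Q/\operatorname{Var}T_n$. Jensen's inequality then gives $\operatorname{Corr}(T_n,T_n^t)\ge\exp(-Ctn^{1/3})$.

(2) Suppose $t_nn^{1/3}\to\infty$. The marginals converge, so it suffices to prove asymptotic independence of finite-dimensional distributions.

Let $\mathbf f=(f_i)$ and $\mathbf g=(g_j)$ be finite lists of values of $\mathcal L_n$. Up to translation and a constant factor, each entry is $n^{-1/3}$ times a function of the type in Section 5, across a slab of height comparable to $n$. By (8) and Cauchy–Schwarz, $\operatorname{Cov}(f_i,P_{t_n}g_j)\to0$.

Let $\varphi,\varphi'$ be bounded functions that are $1$-Lipschitz for the $\ell^1$ norm. The functions $\sum_if_i\pm\varphi(\mathbf f)$ and $\sum_jg_j\pm\varphi'(\mathbf g)$ are nondecreasing in the weights, and $P_t$ preserves monotonicity. The Harris inequality, applied with the four choices of signs, gives Newman's bound
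$$
\big|\operatorname{Cov}(\varphi(\mathbf f),P_{t_n}\varphi'(\mathbf g))\big|\le\sum_{i,j}\operatorname{Cov}(f_i,P_{t_n}g_j)\longrightarrow0.
$$

Conversely, convergence to independent landscapes and (3) force $\operatorname{Corr}(T_n,T_n^{t_n})\to0$. Now apply part (1).

(3) On mean-zero functions of one weight, the operator $g\mapsto\mathbb E[g(\omega'_v)\mid\omega_v]$ has norm at most $e^{-t}$. Taking tensor products gives $\mathbb E[f_S(\omega)f_S(\omega')]\le e^{-t|S|}Q(S)$ for nonempty $S$. Terms with different index sets are orthogonal. Hence $\operatorname{Cov}(f(\omega),f(\omega'))\le\Gamma(t)$, and (8) applies. Bit resampling satisfies the hypothesis, because it contracts mean-zero functions of the bits by a factor $e^{-t}$ in $L^2$. ∎

## References

[ADS] D. Ahlberg, M. Deijfen, M. Sfragara. From stability to chaos in last-passage percolation. *Bull. London Math. Soc.* 56 (2024).

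[AGMT] D. Ahlberg, S. Griffiths, R. Morris, V. Tassion. Quenched Voronoi percolation. *Adv. Math.* 286 (2016).

[AHT] D. Ahlberg, M. Hillairet, E. Toropova. Noise sensitivity in last-passage percolation. arXiv:2601.05361.

[BBS] M. Balázs, O. Busani, T. Seppäläinen. Non-existence of bi-infinite geodesics in the exponential corner growth model. *Forum Math. Sigma* 8 (2020).

[BDMMZ] J. Baik, P. Deift, K. McLaughlin, P. Miller, X. Zhou. Optimal tail estimates for directed last passage site percolation with geometric random variables. *Adv. Theor. Math. Phys.* 5 (2001).

[Bh] M. Bhatia. A non-trivial dynamics on the directed landscape. arXiv:2609.35124.

[BSS] R. Basu, V. Sidoravicius, A. Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.

[Ch] S. Chatterjee. *Superconcentration and Related Topics.* Springer, 2014.

[CP] E. Cator, L. Pimentel. On the local fluctuations of last-passage percolation models. *Stochastic Process. Appl.* 125 (2015).

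[DOV] D. Dauvergne, J. Ortmann, B. Virág. The directed landscape. *Acta Math.* 229 (2022).

[DV] D. Dauvergne, B. Virág. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.

[EJS] E. Emrah, C. Janjigian, T. Seppäläinen. Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique. *Probab. Math. Phys.* 4 (2023).

[FS] W.-T. Fan, T. Seppäläinen. Joint distribution of Busemann functions in the exactly solvable corner growth model. *Probab. Math. Phys.* 1 (2020).

[GGH] S. Ganguly, V. Ginsburg, Z. Himwich. Temperature chaos in directed polymers. arXiv:2607.18194.

[GH] S. Ganguly, A. Hammond. Stability and chaos in dynamical last passage percolation. *Commun. Amer. Math. Soc.* 4 (2024).

[GJR] S. Groathouse, C. Janjigian, F. Rassoul-Agha. Non-existence of non-trivial bi-infinite geodesics in geometric last passage percolation. arXiv:2112.00161.

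[GPS] C. Garban, G. Pete, O. Schramm. The Fourier spectrum of critical percolation. *Acta Math.* 205 (2010).

[J] K. Johansson. Shape fluctuations and random matrices. *Comm. Math. Phys.* 209 (2000).

[LR] M. Ledoux, B. Rider. Small deviations for beta ensembles. *Electron. J. Probab.* 15 (2010).
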